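\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section} \numberwithin{theorem}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Gb}{\overline{\Gamma}}
\newcommand{\dr}{\partial_r}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Rigidity of singularities]{Rigidity of isolated singularities of admissible metrics in conformal geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the singularities of Green's function type for conformal metrics whose Schouten tensor lies in a cone that forces non-negative Ricci curvature. The background is any smooth metric, and neither an equation nor an a priori estimate is assumed. For the $\sigma_k$-cones with $k\geq n/2$, the metric is smooth and Ricci-flat near the singular point, and flat if $n$ is odd. For the other cones we find the optimal remainder, and a necessary and sufficient condition for such a singularity to occur. In particular the Weyl tensor must vanish to order $n-2$. As applications we prove a removable singularity conjecture of Gursky and Viaclovsky, and a purely local Harnack inequality for admissible metrics.
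\end{abstract}
\maketitle

\section{Introduction}

This paper concerns conformal metrics that satisfy a curvature inequality on a punctured ball. Gursky and Viaclovsky \cite{GV1} proved, for a class of fully nonlinear equations, that a solution either extends H\"older continuously across the puncture or blows up like a Green's function. We determine what happens in the second case, and at which points of a manifold it can happen.

We first fix notation. Let $(M^n,g)$ be a smooth Riemannian manifold with $n\geq3$. Let $r$ be the distance from a point $O$, and put $B_\rho=B(O,\rho)$ and $\Omega=B_{r_0}\setminus\{O\}$ with $r_0$ small. Normal polar coordinates are denoted by $(r,\theta)$. Norms, traces and eigenvalues are taken with respect to $g$. If $A$ is the Schouten tensor of $g$, that of $g_u=e^{-2u}g$ is
\begin{equation*}
A_u=A+\nabla^2u+du\otimes du-\tfrac12|\nabla u|^2g.
\end{equation*}
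Let $\Gamma\subset\R^n$ be an open convex symmetric cone with $\Gamma_{\sigma_n}\subset\Gamma\subset\Gamma_{\sigma_1}$ and $\Gamma\neq\Gamma_{\sigma_1}$, where $\Gamma_{\sigma_k}=\{\sigma_1>0,\dots,\sigma_k>0\}$. A symmetric tensor is said to lie in $\Gamma$ if its eigenvalues do. Two numbers, $\gamma\in(2-n,1]$ and $a\in(n-2,\infty]$, are defined by
\begin{equation*}
(\gamma-1,1,\dots,1)\in\partial\Gamma,\qquad (a+1,-1,\dots,-1)\in\partial\Gamma,
\end{equation*}
with $a=\infty$ if $(1,0,\dots,0)\in\partial\Gamma$. In the notation of Li and Nguyen \cite{LN1}, $\gamma=1-\mu_\Gamma^+$ and $a=\mu_\Gamma^--1$. The inclusion $A_u\in\Gb$ forces $Ric(g_u)\geq0$ exactly when $\gamma\geq0$. The cones of \cite{GV1} are those with $\gamma>0$.

\begin{definition}
A function $u$ with values in $[-\infty,\infty)$ is \emph{admissible} if it is upper semicontinuous, finite on a dense set, and $A_\varphi(x)\in\Gb$ whenever $\varphi\in C^2$ touches $u$ from above at $x$. An admissible function on a punctured neighborhood of $O$ has a \emph{pole} at $O$ if $u\leq2\log r+C$ near $O$. We say that $O$ \emph{carries a pole} if such a function exists.
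\end{definition}

Every $u\in C^{1,1}_{loc}$ with $A_u\in\Gb$ almost everywhere is admissible. A \emph{viscosity solution} of $A_u\in\partial\Gamma$ is a continuous real-valued admissible function such that $A_\varphi(x)\notin\Gamma$ whenever $\varphi$ touches $u$ from below at $x$.

When $a<\infty$, some statements are simpler under the following condition.

\vskip.1in\noindent
{\bf (E)} Either $a$ is not an integer, or every $\lambda\in\Gb$ with $(n-1)\lambda_1+(a+1)\sum_{i\geq2}\lambda_i=0$ is a multiple of $(a+1,-1,\dots,-1)$.

\vskip.1in\noindent
{\bf Example 1.} For $\Gamma=\Gamma_{\sigma_k}$ with $k\geq2$ we have $\gamma=2-n/k$ and $a=\infty$.

\vskip.1in\noindent
{\bf Example 2.} Let $\delta>0$ and $k\geq2$, and let $\Gamma$ consist of those $\lambda$ for which $\mu=\lambda+\delta\sigma_1(\lambda)(1,\dots,1)\in\Gamma_{\sigma_k}$. These are the cones of the modified Schouten tensors in \cite{GV1}. The case $k=n$ is the cone $\Gamma_\delta$ of $\delta$-convexity, for which $\gamma=(1+(2-n)\delta)/(1+\delta)$. In all cases $a=n-2+1/\delta$. Condition (E) holds, because its equation says $\sum_{i\geq2}\mu_i=0$, and then $0\leq2\sigma_2(\mu)=-\sum_{i\geq2}\mu_i^2$.

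\subsection{Asymptotics at a pole}
On a curved background the role of $|x|^2$ is played by a canonical smooth function $s$. Along each geodesic issuing from $O$, solve the linear system
\begin{equation}\label{ode}
\dr s=\la\xi,\dr\ra,\qquad \nabla_{\dr}\xi=\kappa\dr-sA(\dr),\qquad \dr\kappa=-A(\dr,\xi)
\end{equation}
for functions $s,\kappa$ and a vector field $\xi$, with $(s,\xi,\kappa)=(0,0,2)$ at $O$. Then $s=r^2+O(r^4)$. Define
\begin{equation*}
N=\sup\{j\in\mathbf{Z}:\ |Ric(s^{-2}g)|=O(r^{j-2})\}\in\{2,3,\dots,\infty\}.
\end{equation*}
Our main result is the following.

\begin{theorem}\label{main}
Let $\gamma>0$ and let $u$ be admissible in $\Omega$. Then either $u$ extends to a $C^\gamma$ function near $O$, or $u$ has a pole at $O$. In the second case there is a constant $c>0$ for which the following hold.

\vskip.05in\noindent
$(i)$ If $a=\infty$, then $e^u=cs$ in $B_{r_1}\setminus\{O\}$, and $g_u$ is smooth and Ricci-flat there. The radius $r_1>0$ does not depend on $u$.

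\vskip.05in\noindent
$(ii)$ If $a<\infty$, then $N\geq a$, and there is a smooth function $\psi\geq0$ on $S^{n-1}$ such that
\begin{equation}\label{expansion}
e^u=cs\,\big(1+\psi(\theta)r^a+o(r^a)\big).
\end{equation}
If {\rm(E)} holds, then $N>a$ and $\psi$ is constant.
\end{theorem}

\begin{remark}
Theorem 1.5 of \cite{GV1} gives $u=2\log r+O(1)$ in the singular case, for $C^4$ solutions of an equation whose right side vanishes near $O$. Trudinger and Wang \cite{TW} obtained the dichotomy, with $u=2\log r+C+o(1)$, for limits of smooth admissible functions on the whole ball; see also \cite{Li}. For Euclidean $g$, part $(i)$ is due to them when $\Gamma=\Gamma_{\sigma_k}$, and to Li and Nguyen \cite[Theorem 1.4]{LN1} in general. The first assertion of Theorem \ref{main} is thus a modest extension of known results. What is new is $(i)$ on a curved background, and $(ii)$.
\end{remark}

\subsection{Which points carry a pole}
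The restrictions in Theorem \ref{main} are the only ones, and the exponent $a$ is optimal.

\begin{theorem}\label{exist}
Let $\gamma\geq0$.

\vskip.05in\noindent
$(i)$ If $a=\infty$, then $O$ carries a pole if and only if $s^{-2}g$ is Ricci-flat near $O$.

\vskip.05in\noindent
$(ii)$ If $a<\infty$ and {\rm(E)} holds, then $O$ carries a pole if and only if $N>a$. In that case every constant $\psi\geq0$ occurs in \eqref{expansion}. If moreover $\gamma>0$, some viscosity solution of $A_u\in\partial\Gamma$ has a pole at $O$.
\end{theorem}

For cones that violate (E), a necessary and sufficient condition is given in Proposition \ref{criterion}.

These conditions can be expressed through the conformal curvature. For $n\geq4$ let $m\in\{0,1,\dots,\infty\}$ be the order of vanishing at $O$ of the Weyl tensor $W$. For $n=3$ let $m-1$ be that of the Cotton tensor.

\begin{theorem}\label{weyl}
Let $\gamma\geq0$.

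\vskip.05in\noindent
$(i)$ If $O$ carries a pole, then $|W|=O(r^{n-2})$.

\vskip.05in\noindent
$(ii)$ If $n$ is odd and $a=\infty$, then $O$ carries a pole if and only if $g$ is conformally flat near $O$. Every metric $g_u$ with a pole is then flat near $O$.

\vskip.05in\noindent
$(iii)$ If $n$ is odd, $a<\infty$ and {\rm(E)} holds, then $O$ carries a pole if and only if $m>a-2$.
\end{theorem}

\begin{remark}\label{calabi}
In even dimensions the order $n-2$ is optimal for every cone. On $\mathbf{C}^{n/2}$ consider the real analytic metric
\begin{equation*}
g=(1+|x|^n)^{2/n}\Big(|dx|^2-\frac{|x|^{n-2}}{1+|x|^n}\Big|\sum\bar x_j\,dx_j\Big|^2\Big);
\end{equation*}
compare K\"uhnel and Rademacher \cite{KR}. In the coordinates $z=x/|x|^2$, the metric $|x|^{-4}g$ is Calabi's Ricci-flat K\"ahler metric, whose potential $\Phi(|z|^2)$ satisfies $\Phi'(t)=(1+t^{-n/2})^{2/n}$. Since $\Phi=|z|^2+c|z|^{2-n}+\cdots$ with $c\neq0$, its curvature has exact order $|z|^{-n-2}$. So $u=2\log|x|$ has a pole, $A_u=0$, and $m=n-2$.

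It is stated without proof in \cite[Remark 1.10]{GV1} that a singular solution forces the end to be Euclidean. For $a=\infty$ this is therefore true when $n$ is odd and false when $n$ is even.
\end{remark}

\subsection{H\"older extension and the Harnack inequality}
Let $F$ be continuous on $\Gb$, symmetric, and homogeneous of degree one.

\begin{corollary}\label{conj}
Let $\gamma>0$, and let $u\in C^{1,1}_{loc}(\Omega)$ satisfy $A_u\in\Gb$ and $F(A_u)=fe^{-2u}$ almost everywhere, with $f\geq0$. Then $u$ has a $C^\gamma$ extension across $O$, unless $a<\infty$ and $\int_{B_r}f=O(r^{n+a+2})$, or $a=\infty$ and $f=0$ almost everywhere near $O$.
\end{corollary}

In particular the singularity is removable when $f\geq c_0>0$. This was proved in \cite[Theorem 1.24]{GV1} for locally conformally flat $g$, and conjectured in general in \cite[Remark 1.25]{GV1}.

On a closed manifold other than the conformal sphere, Trudinger and Wang \cite{TW} proved a Harnack inequality for admissible metrics. Their proof is global: like the compactness theorem of \cite{GV2}, it rests on Bishop's volume comparison. Our results give a local version.

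\begin{corollary}\label{harnack}
Let $\gamma>0$, and let $U\subset M$ be a connected open set, no point of which carries a pole. For each non-empty compact $K\subset U$ there is a constant $C$ such that
\begin{equation*}
\|u-\max_Ku\|_{C^\gamma(K)}\leq C
\end{equation*}
for every admissible $u$ on $U$. The hypothesis holds if at each point one of $W,\nabla W,\dots,\nabla^{n-3}W$ is non-zero. It also holds if $n$ is odd, $a=\infty$, and $g$ is not conformally flat on any open subset of $U$.
\end{corollary}

The hypothesis is necessary. If $u$ has a pole at $O$ and $\Lambda$ is large, the functions $\max(u,\Lambda r^2-j)$ are admissible in a fixed ball about $O$, and their oscillation is unbounded as $j\to\infty$.

\subsection{The remaining cones}
We say that \eqref{expansion} holds \emph{in the mean} if the average over $B_r$ of the absolute value of the error term is $o(r^a)$. We write $e^u\mathring A_u$ for the trace-free part of $\nabla^2e^u+e^uA$. This is a measure for every admissible $u$ (Lemma \ref{measure}).

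\begin{theorem}\label{rest}
Let $u$ be admissible in $\Omega$.

\vskip.05in\noindent
$(i)$ Let $\gamma=0$ and $\Theta=\liminf_{x\to O}u/\log r$. Then $0\leq\Theta\leq2$ and $u\leq\Theta\log r+C$. Every value in $[0,2)$ occurs on every background. If $\Theta=2$, then $(i)$ and $(ii)$ of Theorem \ref{main} hold, with \eqref{expansion} in the mean.

\vskip.05in\noindent
$(ii)$ Let $\gamma<0$. Then every point carries a pole. If $u$ has a pole at $O$ and
\begin{equation}\label{decay}
\int_{B_r\setminus\{O\}}e^u|\mathring A_u|=o(r^{n-\gamma}),
\end{equation}
then $(i)$ and $(ii)$ of Theorem \ref{main} hold, with \eqref{expansion} in the mean.
\end{theorem}

So $\gamma\geq0$ is the exact range in which poles are obstructed. In \eqref{decay} one cannot replace $o$ by $O$, as the solution $u=\frac2\gamma\log(1+|x|^\gamma)$ on $\R^n\setminus\{0\}$ shows. The existence of poles for $\gamma<0$ is known from the work of Li and Nguyen \cite{LN2} on Green's functions.

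For solutions of the degenerate equation, the barriers used in Theorem \ref{rest} also give the leading term. The Euclidean case of the next result is in \cite{LN1}, whose method we follow.

\begin{proposition}\label{bocher}
Let $u$ be a locally Lipschitz viscosity solution of $A_u\in\partial\Gamma$ in $\Omega$ with $|\nabla u|\leq C/r$. If $\gamma=0$, then $u=\Theta\log r+O(1)$. If $\gamma<0$, then $u=O(1)$ or $u=2\log r+O(1)$.
\end{proposition}

We do not remove the gradient bound from this proposition. Nor do we classify the singularities other than poles that occur for $\gamma\leq0$ and $f>0$; for those, in the flat case, see \cite{HLT}.

\subsection{The method}
For every vector field $Y$, admissibility implies a linear inequality for $e^u$. We take $Y=\xi/s$. With this choice the contracted Bianchi identity gives a monotonicity formula whose error terms are bounded by the non-negative measure that it controls. The formula is a linear relative of the Pohozaev identity of Schoen \cite{S}, and it requires no regularity of $u$.

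The system \eqref{ode} is radial parallel transport for the tractor connection of \cite{BEG}, and $Y$ corresponds to a normal Weyl structure in the sense of \cite{CS}. Gover \cite{Go} showed that the Weyl, Cotton and Bach tensors vanish at a zero of a smooth function $v$ for which $v^{-2}g$ is Ricci-flat. The order $n-2$ in Theorem \ref{weyl} matches the decay rate of Ricci-flat ALE ends \cite{CT}, \cite{WY}.

\section{Preliminary estimates for admissible functions}

Write $g_T=g-dr^2$, so that $\nabla^2r=g_T/r+O(r)$. If $\varphi=\varphi(r)$ and $y=r\varphi'$ is bounded, then
\begin{equation}\label{radial}
A_\varphi=(y'/r-b)\,dr^2+b\,g_T+O(1),\qquad b=\frac{y(2-y)}{2r^2}.
\end{equation}

\subsection{Linear inequalities}
For a symmetric tensor $P$ and a unit vector $e$, put
\begin{equation*}
p(P)=P(e,e),\qquad \ell(P)=\frac{\tr P-P(e,e)}{n-1}.
\end{equation*}
Unless stated otherwise, $e=\dr$.

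\begin{lemma}\label{cone}
If $P\in\Gb$, then $|P|\leq C\tr P$, and for every $e$
\begin{equation}\label{pl}
p+(1-\gamma)\ell\geq0,\qquad p+(1+a)\ell\geq0.
\end{equation}
When $a=\infty$ the second inequality means $\ell\geq0$. If $a<\infty$ and it is an equality, then $e$ is an eigenvector of $P$. Finally, $a\geq2n-4$ if $\gamma\geq0$.
\end{lemma}

\begin{proof}
The symmetric matrices in $\Gb$ form a convex cone. Averaging $P$ over the orthogonal maps fixing $e$ gives $(p,\ell,\dots,\ell)\in\Gb$. The pairs $(p,\ell)$ with this property form a planar convex cone, bounded by the rays through $(\gamma-1,1)$ and $(1,-1/(1+a))$. This proves \eqref{pl}.

As a function of $e$, $p+(1+a)\ell$ is a constant minus a positive multiple of $P(e,e)$. So it can vanish only where $P(e,e)$ is maximal. The first inequality in \eqref{pl} says that $(n-2+\gamma)P\geq-(1-\gamma)(\tr P)g$, which bounds $|P|$. Applied to $(a+1,-1,\dots,-1)$, it gives the last assertion.
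\end{proof}

Given a smooth vector field $Y$, define linear operators
\begin{equation*}
\omega f=\nabla f-fY,\qquad Pf=\nabla^2f+fA-\big(\la Y,\nabla f\ra-\tfrac12|Y|^2f\big)g.
\end{equation*}
For $v=e^u\in C^2$ one has
\begin{equation}\label{PA}
Pv=vA_u+\frac{|\omega v|^2}{2v}\,g.
\end{equation}

\begin{lemma}\label{measure}
Let $u$ be admissible and $v=e^u$. Then $Pv\in\Gb$ in the viscosity sense, and the distribution $Pv$ is a Radon measure with values in $\Gb$. Moreover, $v$ equals its essential upper limit at each point.
\end{lemma}

\begin{proof}
Let $\varphi$ touch $v$ from above at $x$. If $v(x)>0$, then $P\varphi(x)\in\Gb$ by \eqref{PA}. If $v(x)=0$, then $P\varphi(x)=\nabla^2\varphi(x)\geq0$.

Now let $\beta$ be a positive definite matrix in the cone dual to $\Gb$, taken constant in a local orthonormal frame. Then $v$ is a viscosity subsolution of $\la\beta,Pv\ra=0$. This is a linear, uniformly elliptic equation with smooth coefficients, and locally its zeroth order term can be removed by dividing by a positive solution. For such equations, an upper semicontinuous viscosity subsolution is a distributional subsolution and equals its essential upper limit \cite[Theorem 1.1 and Corollary 9.4]{HL}. These $\beta$ are dense in the dual cone, which has interior by Lemma \ref{cone}. The lemma follows.
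\end{proof}

With $Y=0$ we get $\Delta v+\sigma_1(A)v\geq0$. Hence $v\in W^{1,2}_{loc}$, and $v$ obeys the Caccioppoli inequality and the local maximum principle \cite{GT}.

\subsection{Pointwise estimates}
The next lemma is a weak form of the two pointwise bounds in \cite[Section 4]{GV1}.

\begin{lemma}\label{bounds}
If $u$ is admissible in $\Omega$, then $2\log r-C\leq\max_{\partial B_r}u\leq C$ for small $r$.
\end{lemma}

\begin{proof}
Let $w=e^{-(n-2)u/2}$, and let $L=\Delta-\frac{n-2}{4(n-1)}R$ be the conformal Laplacian. Since $\Gamma\subset\Gamma_{\sigma_1}$, the quotient $w/h$ has no finite local minimum in a region where $h$ is smooth, $h>0$ and $Lh>0$. Fix a small $\rho$.

First let $h=1+r-\epsilon r^{-1/2}$, which satisfies $Lh>0$ for $0<r\leq\rho$. The infimum of $w/h$ over $\{h>0\}\cap\overline{B}_\rho$ is attained on $\partial B_\rho$. Letting $\epsilon\to0$ bounds $w$ from below.

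Next let $h=r^{2-n}-r^{5/2-n}-C_\rho$, with $C_\rho$ chosen so that $h=0$ on $\partial B_\rho$. Again $Lh>0$. Fix $x_0\in B_\rho$ with $w(x_0)<\infty$. For small $t$, the minimum of $w/h$ over $\{t\leq r<\rho\}$ is attained on $\partial B_t$, and it is at most $(w/h)(x_0)$. Thus $\min_{\partial B_t}w\leq Ct^{2-n}$.
\end{proof}

\subsection{H\"older estimates}
We use the barrier method of \cite{GV1} and \cite{TW}.

\begin{lemma}\label{holder}
Let $\gamma>0$. Let $V\leq K$ be a real-valued upper semicontinuous function on a ball $B(x_0,2\rho)$, possibly with one point removed. Suppose that $\nabla^2V+K(1+|\nabla V|)g\in\Gb$ in the viscosity sense. Then
\begin{equation*}
V(x)-V(y)\leq C\big(1+K-V(y)\big)\,d(x,y)^\gamma
\end{equation*}
for $y\in B(x_0,\rho)$ and $d(x,y)\leq t_0$. Here $C$ and $t_0$ depend only on $K$, $\rho$, $\gamma$ and bounds for $g$.
\end{lemma}

\begin{proof}
Fix $\alpha\in[\gamma/2,\gamma)$. Let $t=d(\cdot,y)$, and put $\mathcal{L}f=(p+(1-\alpha)\ell)(\nabla^2f)$ with $e=\nabla t$. On $\Gb$ we have $p+(1-\alpha)\ell\geq0$, by \eqref{pl} and $p+(n-1)\ell\geq0$. Hence $\mathcal{L}V\geq-2K(1+|\nabla V|)$. The function $\Phi=t^\alpha-t^{\alpha+1/2}$ satisfies
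\begin{equation*}
\mathcal{L}\Phi+2K|\nabla\Phi|\leq-\tfrac14t^{\alpha-3/2}+Ct^{\alpha-1}\leq-2K-1
\end{equation*}
for $0<t\leq t_0$, with $t_0$ independent of $\alpha$. Put $\Lambda=1+(K-V(y))/\Phi(t_0)$. Then $V-V(y)-\Lambda\Phi$ is non-positive at $y$ and on $\partial B(y,t_0)$. It cannot have a positive interior maximum, so it is non-positive in $B(y,t_0)$ if this ball does not contain the puncture.

If it does, note that $\mathcal{L}$ is uniformly elliptic, with smooth coefficients near the puncture. Take coordinates $z$ centered there in which the leading part of $\mathcal{L}$ at $z=0$ is the Laplacian, and let $\eta=|z|^{-1/2}$. Then $\mathcal{L}\eta+2K|\nabla\eta|$ is negative near $z=0$ and bounded elsewhere. So the same argument applies to $V-V(y)-\Lambda\Phi-\epsilon\eta$ for small $\epsilon$. Let $\epsilon\to0$ and then $\alpha\to\gamma$.
\end{proof}

\begin{proposition}\label{dich}
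If $\gamma>0$ and $u$ is admissible in $\Omega$, then $V=e^{\gamma u/2}$ extends to a $C^\gamma$ function near $O$. If $V(O)>0$ then so does $u$, and if $V(O)=0$ then $u$ has a pole.
\end{proposition}

\begin{proof}
As in \cite[Theorem 3.1]{GV1}, for smooth $u$ we have
\begin{equation}\label{power}
\nabla^2V+\tfrac\gamma2VA=\tfrac\gamma2V\Big(A_u+\tfrac12|\nabla u|^2g-\big(1-\tfrac\gamma2\big)du\otimes du\Big).
\end{equation}
The last two terms together have eigenvalues $\frac12|\nabla u|^2(\gamma-1,1,\dots,1)\in\Gb$. Applying this to test functions, as in Lemma \ref{measure}, we find $\nabla^2V+\frac\gamma2VA\in\Gb$ in the viscosity sense. By Lemma \ref{bounds}, $0\leq V\leq C$, so Lemma \ref{holder} applies. If $V(O)=0$, then $V\leq Cr^\gamma$.
\end{proof}

\section{A monotonicity formula}

In this section $\gamma$ is arbitrary.

\subsection{The choice of $Y$}
The system \eqref{ode} says that $I=(s,\xi,\kappa)$ is parallel along radial geodesics for the connection
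\begin{equation}\label{tractor}
D_X(s,\xi,\kappa)=\big(Xs-\la\xi,X\ra,\ \nabla_X\xi+sA(X)-\kappa X,\ X\kappa+A(X,\xi)\big).
\end{equation}
Hence $I$ is smooth near $O$. From \eqref{ode} we read off
\begin{equation*}
|\xi|^2=2s\kappa,\quad s=r^2+O(r^4),\quad \xi=2r\dr+O(r^3),\quad \kappa=2+O(r^2).
\end{equation*}
From now on $Y=\xi/s$. Thus $Y=2\dr/r+Y_1$, with $|Y_1|=O(r)$ and $|\nabla Y_1|=O(1)$. Put
\begin{equation*}
\mathcal{R}(X)=\nabla_XY+A(X)+\la X,Y\ra Y-\tfrac12|Y|^2X.
\end{equation*}
The terms of order $r^{-2}$ cancel, so $\mathcal{R}=O(1)$. Since $\kappa/s=\frac12|Y|^2$, the first two equations of \eqref{ode} give
\begin{equation}\label{gauge}
\la\omega s,\dr\ra=0,\qquad \mathcal{R}(\dr)=0.
\end{equation}

\begin{lemma}\label{identities}
Let $f$ be a distribution on a punctured ball where $s>0$, and let $Tf=(\tr Pf)g-Pf$. Then
\begin{align}
(\dv Tf)(X)&=-(n-1)\big[Pf(X,Y)+\la\mathcal{R}(X),\omega f\ra\big],\label{div}\\
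\nabla_{\dr}\omega f-S\,\omega f&=Pf(\dr),\label{ray}
\end{align}
where $SX=\la Y,X\ra\dr-\la X,\dr\ra Y$ is skew-symmetric and $|S|=O(r)$.
\end{lemma}

\begin{proof}
Put $q=\la Y,\nabla f\ra-\frac12|Y|^2f$, so that $\nabla^2f=Pf-fA+qg$. We use
\begin{equation*}
\dv(\Delta f\,g-\nabla^2f)=-Ric(\nabla f),\qquad \dv(\sigma_1(A)g-A)=0,
\end{equation*}
and $Ric=(n-2)A+\sigma_1(A)g$. These give $\dv Tf=-(n-1)(A(\nabla f)+dq)$. Now
\begin{equation*}
Xq=\la\nabla_XY,\omega f\ra+\nabla^2f(X,Y)-\tfrac12|Y|^2Xf.
\end{equation*}
Substituting for $\nabla^2f$ yields $A(\nabla f,X)+Xq=Pf(X,Y)+\la\mathcal{R}(X),\omega f\ra$, which is \eqref{div}. The same substitution in $\nabla_X\omega f=\nabla^2f(X)-(Xf)Y-f\nabla_XY$ gives
\begin{equation*}
\nabla_X\omega f=Pf(X)+\la Y,\omega f\ra X-\la\omega f,X\ra Y-f\mathcal{R}(X).
\end{equation*}
With $X=\dr$ this is \eqref{ray}. The radial part of $Y$ does not contribute to $S$, so $|S|=O(r)$.
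\end{proof}

\begin{lemma}\label{Q}
Let $Q=Ps$. Then $sQ$ is smooth near $O$ and vanishes there to order exactly $N+2$. Moreover, $\omega s=O(r^{N+1})$ and $Q(\dr,\dr)=O(r^{N+2})$.
\end{lemma}

\begin{proof}
We have $sQ=s\nabla^2s+s^2A-(\la\xi,\nabla s\ra-s\kappa)g$, which is smooth and $O(r^4)$. Suppose $Q=O(r^j)$ with $j\geq2$. By \eqref{ray}, $|\omega s|\leq\int_0^r|Q|=O(r^{j+1})$. By \eqref{ray} and \eqref{gauge}, $Q(\dr,\dr)=-\la S\omega s,\dr\ra=O(r^{j+2})$. By \eqref{PA}, $sA_{\log s}=Q+O(r^{2j})$. So $Q$ and $sA_{\log s}$ vanish to the same order, which is $N$.
\end{proof}

\subsection{The formula}
Let $u$ be admissible in $\Omega$ and $v=e^u$. Let $\bar\tau$, $\bar p$ and $\bar\ell$ be the images under $r$ of the measures $\tr Pv$, $p(Pv)$ and $\ell(Pv)$. They are measures on an interval $(0,r_1)$, with $\bar\tau=\bar p+(n-1)\bar\ell\geq0$.

\begin{proposition}\label{mono}
There are $r_1,C_0>0$, independent of $u$, such that $\bar\ell$ is a function of locally bounded variation on $(0,r_1)$ and
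\begin{equation}\label{formula}
d\big(r^{3-2n}\bar\ell\,\big)=-(1+\varepsilon(r))\,r^{2-2n}\,d\bar\tau,\qquad |\varepsilon(r)|\leq C_0r^2\leq\tfrac12.
\end{equation}
\end{proposition}

\begin{proof}
Test \eqref{div} with $X=\chi(r)\dr$, where $\chi\in C_c^\infty(0,r_1)$. By \eqref{gauge},
\begin{equation*}
\int\chi'\,Tv(\dr,\dr)+\chi\la Tv,\nabla^2r\ra=(n-1)\int\chi\,Pv(\dr,Y).
\end{equation*}
Here $Tv(\dr,\dr)=(n-1)\ell$ and $\la Tv,g_T\ra=(n-1)(\tr Pv-\ell)$. Replace $\nabla^2r$ by $g_T/r$ and $Y$ by $2\dr/r$. Since $|Pv|\leq C\tr Pv$, the error is at most $C\int r|\chi|\,d\bar\tau$. Hence, as distributions,
\begin{equation*}
r\bar\ell\,'=\bar\tau-\bar\ell-2\bar p-\varepsilon\bar\tau=(2n-3)\bar\ell-(1+\varepsilon)\bar\tau,
\end{equation*}
where $\varepsilon$ is a Borel function with $|\varepsilon|\leq C_0r^2$. This is \eqref{formula}.
\end{proof}

If $a<\infty$, put $a_0=a+2-n>0$ and $\nu=\bar p+(1+a)\bar\ell=\bar\tau+a_0\bar\ell$. By \eqref{pl}, $\nu\geq0$.

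\begin{proposition}\label{gap}
One of the following holds.

\vskip.05in\noindent
{\rm(A)} There is $c_1>0$ with $\bar\ell(r)\geq c_1r^{n-1-\gamma}$ for small $r$.

\vskip.05in\noindent
{\rm(B)} Either $a=\infty$ and $Pv=0$ in $B_{r_1}\setminus\{O\}$, or $a<\infty$ and, for some $M_0\geq0$,
\begin{equation}\label{B}
\bar\ell(r)=-(M_0+o(1))r^{n-1+a},\qquad \nu((0,r))=o(r^{n+a}).
\end{equation}
In the latter case $\bar\tau((0,r))\leq Cr^{n+a}$.
\end{proposition}

\begin{proof}
By \eqref{formula}, $H=r^{3-2n}\bar\ell$ is non-increasing. By \eqref{pl}, $\bar\tau\geq(n-2+\gamma)\bar\ell$. Suppose $H(r_2)>0$ for some $r_2$. Then on $(0,r_2)$ we have $H>0$ and
\begin{equation*}
dH\leq-(1-C_0r^2)(n-2+\gamma)H\,dr/r.
\end{equation*}
Integrating gives $H\geq c_1r^{2-n-\gamma}$, which is (A).

Otherwise $H\leq0$ on $(0,r_1)$. If $a=\infty$, then $\bar\ell\geq0$ by \eqref{pl}. So $H=0$, and $\bar\tau=0$ by \eqref{formula}. If $a<\infty$, then $\bar\tau=\nu-a_0\bar\ell$ gives
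\begin{equation*}
d|H|\geq(1-C_0r^2)\big(a_0|H|\,dr/r+r^{2-2n}d\nu\big).
\end{equation*}
Therefore $G=e^{C_0a_0r^2/2}r^{-a_0}|H|$ satisfies $dG\geq\frac12r^{-n-a}d\nu$. Thus $G$ has a limit $M_0\geq0$ at $0$, and $\int_0r^{-n-a}d\nu<\infty$. This proves \eqref{B}, and the bound on $\bar\tau=\nu-a_0\bar\ell$ follows.
\end{proof}

\begin{proposition}\label{notA}
Suppose $u$ has a pole at $O$. If $\gamma\geq0$, or if $\gamma<0$ and \eqref{decay} holds, then {\rm(B)} holds.
\end{proposition}

\begin{proof}
Let $\Delta_T$ be the Laplacian of the geodesic spheres. Then
\begin{equation*}
(n-1)\ell(Pv)=\Delta_Tv+\la Z,\nabla v\ra+\zeta v,
\end{equation*}
where $Z=(\Delta r)\dr-(n-1)Y$ and $\zeta=2(n-1)r^{-2}+O(1)$. We have $Z=-(n-1)\dr/r+Z_1$, with $Z_1=O(r)$ and $\dv Z_1=O(1)$. Integrating by parts,
\begin{equation*}
\int\chi\bar\ell\,dr=\int v\,\big[r^{-n-1}(r^n\chi)'+O(r|\chi'|+|\chi|)\big]\,dvol_g.
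\end{equation*}
Suppose (A) holds on $(0,r_2)$. Take $\chi=r^{-n}\eta$, where $0\leq\eta\leq1$, $\int|\eta'|\leq2$, and $\eta$ increases to the characteristic function of $(0,r_2)$. Since $0\leq v\leq Cr^2$, the right side stays bounded. Hence
\begin{equation}\label{integrable}
\int_0^{r_2}r^{-n}\bar\ell\,dr<\infty.
\end{equation}
This contradicts (A) when $\gamma\geq0$.

Now let $\gamma<0$, and put $\bar e=\bar p-\bar\ell$. The quantity $p-\ell$ depends only on the trace-free part of $Pv$, which is $e^u\mathring A_u$. So \eqref{decay} gives $|\bar e|((0,r))=o(r^{n-\gamma})$. Substituting $\bar\tau=n\bar\ell+\bar e$ in \eqref{formula}, we get
\begin{equation*}
r\bar\ell\,'=(n-3-n\varepsilon)\bar\ell-(1+\varepsilon)\bar e.
\end{equation*}
Thus $J=r^{3-n}\bar\ell\,\exp\big(n\int_0^r\varepsilon(t)\,dt/t\big)$ satisfies $|dJ|\leq Cr^{2-n}d|\bar e|$. By \eqref{integrable}, $\liminf_{r\to0}J=0$. Hence $J=o(r^{2-\gamma})$, that is, $\bar\ell=o(r^{n-1-\gamma})$. This again contradicts (A).
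\end{proof}

\section{The proof of Theorems \ref{main} and \ref{exist}}\label{proofs}

In Sections \ref{lead} and \ref{remainder} we assume only that $u$ has a pole and that (B) holds. We prove $(i)$ and $(ii)$ of Theorem \ref{main}, with \eqref{expansion} in the mean, and uniformly if $\gamma>0$. Together with Propositions \ref{dich} and \ref{notA}, this proves Theorem \ref{main}.

\subsection{The leading term}\label{lead}
Write $\|f\|_r=\int_{S^{n-1}}|f(r,\theta)|\,d\theta$.

\begin{lemma}\label{leading}
There is $c>0$ such that $\|\omega v\|_r\leq Cr^{a+1}$ and $\|v-cs\|_r\leq Cr^{a+2}$ for almost all small $r$. If $a=\infty$, both norms vanish for almost all $r<r_1$.
\end{lemma}

\begin{proof}
Use an orthonormal frame that is parallel along rays for $\nabla_{\dr}-S$. By \eqref{ray}, the radial derivatives of the components of $\omega v$ are the components of $Pv(\dr)$. So for almost all $t<r$,
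\begin{equation*}
\|\omega v\|_r\leq\|\omega v\|_t+C\int_t^r\rho^{1-n}\,d\bar\tau(\rho).
\end{equation*}
Since $v\leq Cr^2$, the Caccioppoli inequality shows that the mean of $|\omega v|$ over $B_{2t}\setminus B_t$ is $O(t)$. Letting $t\to0$ and using (B) gives the first bound.

Next,
\begin{equation*}
\nabla(v/s)=s^{-1}\omega v-vs^{-2}\omega s,
\end{equation*}
and $\omega s$ is tangential and $O(r^3)$. The radial component shows that $v/s$ tends to a function $c(\theta)\geq0$ in $L^1(S^{n-1})$, with error $O(r^a)$, or with no error if $a=\infty$. The tangential component shows that $\|\nabla_\theta(v/s)\|_r\to0$. So $c$ is constant. If $c=0$, the local maximum principle gives $v=o(r^2)$, contrary to Lemma \ref{bounds}.
\end{proof}

Suppose $a=\infty$. Then $v=cs$ almost everywhere in $B_{r_1}\setminus\{O\}$, and hence everywhere by Lemma \ref{measure}. Since $Pv=0$ and $\omega v=0$, \eqref{PA} gives $A_u=0$. This proves part $(i)$ of Theorem \ref{main}.

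\subsection{The remainder}\label{remainder}
Let $a<\infty$, and normalize $c=1$. Put $\phi=v-s$. In normal coordinates define
\begin{equation*}
\phi_\epsilon(x)=\epsilon^{-a-2}\phi(\epsilon x),\quad Q_\epsilon(x)=\epsilon^{-a}Q(\epsilon x),\quad \mu_\epsilon(x)=\epsilon^{-a}(Pv)(\epsilon x).
\end{equation*}
Then $\mu_\epsilon=Q_\epsilon+P^\epsilon\phi_\epsilon$, where $P^\epsilon$ is the operator formed with the rescaled metric and vector field. On $\R^n\setminus\{0\}$ its coefficients converge smoothly to those of
\begin{equation*}
P^0f=D^2f-2\big(r^{-1}\dr f-r^{-2}f\big)|dx|^2.
\end{equation*}
We record, for $e$ tangent to the sphere, that
\begin{gather}
P^0f(\dr,\dr)=\dr^2f-2r^{-1}\dr f+2r^{-2}f,\qquad P^0f(\dr,e)=\la\dr(r^{-1}\nabla_\theta f),e\ra,\label{flat1}\\
P^0(r^{b+2})=b\,r^b\big((b+1)dr^2-g_T\big).\label{flat2}
\end{gather}

The measures $\mu_\epsilon$ are locally bounded by (B), and $\phi_\epsilon$ is bounded in $L^1_{loc}$ by Lemma \ref{leading}. So $Q_\epsilon$ is bounded as a family of distributions. By Lemma \ref{Q} this forces $N\geq a$. Consequently $Q_\epsilon$ converges to a smooth tensor $Q_0$ on $\R^n\setminus\{0\}$, homogeneous of degree $a$, with $Q_0(\dr,\dr)=0$. Moreover, $Q_0=0$ if and only if $N>a$.

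Since $\nabla\phi=\omega v-\omega s+\phi Y$, the family $\phi_\epsilon$ is bounded in $W^{1,1}_{loc}$. Along a subsequence, $\phi_\epsilon\to\phi_0$ in $L^1_{loc}$ and $\mu_\epsilon\to\mu_0$ weakly, where
\begin{equation*}
\mu_0=Q_0+P^0\phi_0\in\Gb,\qquad \|\phi_0\|_r\leq Cr^{a+2}.
\end{equation*}
By \eqref{B}, the non-negative measure $p(\mu_0)+(1+a)\ell(\mu_0)$ vanishes. By Lemma \ref{cone}, $\mu_0(\dr,e)=0$ for tangential $e$.

We now identify $\phi_0$. By \eqref{flat1} and the bound on $\|\phi_0\|_r$,
\begin{equation*}
\la r^{-1}\nabla_\theta\phi_0,e\ra=-\frac{r}{a+1}\,Q_0(\dr,e).
\end{equation*}
By \eqref{B}, the spherical mean $\bar\phi_0$ satisfies
\begin{equation*}
\bar\phi_0''-2r^{-1}\bar\phi_0'+2r^{-2}\bar\phi_0=(a+1)M_0\,r^a/|S^{n-1}|.
\end{equation*}
The homogeneous solutions $r$ and $r^2$ are excluded by the same bound. Hence $\phi_0=r^{a+2}\psi(\theta)$, where $\psi$ is smooth and is determined by $Q_0$ and $M_0$. It is constant if $Q_0=0$. Since $\psi$ does not depend on the subsequence, \eqref{expansion} holds in the mean. We also have
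\begin{equation}\label{star}
Q_0+P^0(r^{a+2}\psi)\in\Gb\quad\text{on }\R^n\setminus\{0\}.
\end{equation}
Finally, $p(\mu_0)=a(a+1)\psi r^a$ and $0\leq\tr\mu_0=\frac{a_0}{a+1}p(\mu_0)$, so $\psi\geq0$.

Assume (E). If $a$ is not an integer, then $N>a$ and $\psi$ is constant. If $a$ is an integer, (E) gives
\begin{equation*}
\mu_0=a\psi r^a\big((a+1)dr^2-g_T\big).
\end{equation*}
Rescale \eqref{div} with $f=v$. The term containing $\mathcal{R}$ disappears in the limit, by Lemma \ref{leading}. For tangential $e$ we obtain
\begin{equation*}
\dv\big((\tr\mu_0)|dx|^2-\mu_0\big)(e)=0.
\end{equation*}
The left side is $a(a_0+1)r^a\,e(\psi)$, so $\psi$ is constant. By \eqref{flat2}, $\mu_0=P^0\phi_0$. Hence $Q_0=0$ and $N>a$.

It remains to show that the convergence is locally uniform when $\gamma>0$. We have $P^\epsilon\phi_\epsilon+Q_\epsilon\in\Gb$ in the viscosity sense. Taking the trace, the local maximum principle bounds $\phi_\epsilon$ from above on compact sets. The zeroth order coefficient of $P^\epsilon$ is positive definite for small $\epsilon$. So $\phi_\epsilon$ satisfies the hypothesis of Lemma \ref{holder}, with $K$ independent of $\epsilon$. That lemma and the $L^1$ bound give first a lower bound for $\phi_\epsilon$, and then equicontinuity. This completes the proof of Theorem \ref{main}. \qed

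\subsection{Construction of poles}

\begin{proposition}\label{criterion}
Let $\gamma\geq0$ and $a<\infty$. Then $O$ carries a pole if and only if $N\geq a$ and \eqref{star} holds for some $\psi\in C^\infty(S^{n-1})$. Every such $\psi$ occurs in \eqref{expansion}.
\end{proposition}

\begin{proof}
Necessity was shown above. For sufficiency choose $a<b<\lfloor a\rfloor+1$, and let
\begin{equation*}
v=s+r^{a+2}\psi+r^{b+2}.
\end{equation*}
By Lemma \ref{Q}, $Q=Q_0+o(r^b)$ and $|\omega v|^2/v=O(r^{2a})=o(r^b)$, because $a>1$. So \eqref{PA} and \eqref{flat2} give
\begin{equation*}
vA_{\log v}=Q_0+P^0(r^{a+2}\psi)+b\,r^b\big((b+1)dr^2-g_T\big)+o(r^b).
\end{equation*}
Since $b>a$, the vector $(b+1,-1,\dots,-1)$ lies in the open cone $\Gamma$. Therefore $A_{\log v}\in\Gamma$ for small $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Necessity follows from Proposition \ref{notA} and Sections \ref{lead}--\ref{remainder}. In $(i)$ the converse is clear: take $u=\log s$. In $(ii)$, if $N>a$ then $Q_0=0$, and by \eqref{flat2} every constant $\psi\geq0$ satisfies \eqref{star}.

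Let $\underline u=\log v$ be one of the resulting functions, and put $\overline u=2\log r+r^{1/2}+C$. On a small punctured ball $\underline u\leq\overline u$, and $\sigma_1(A_{\overline u})<0$ by \eqref{radial}. Let $u$ be the supremum of the admissible functions lying between $\underline u$ and $\overline u$. By Perron's method \cite[Section 4]{CIL}, $u$ is admissible, and its lower semicontinuous envelope has the required property for test functions from below. If $\gamma>0$, then $u$ is continuous by Proposition \ref{dich}. So it is a viscosity solution with a pole.
\end{proof}

\section{The Weyl tensor at a pole}

\begin{proposition}\label{order}
We have $N\geq m+2$, with equality if $n$ is odd or $m<n-2$.
\end{proposition}

The proof uses an algebraic lemma. We regard a Weyl tensor as a 2-form in its first two arguments, and we extend the Euclidean inner product bilinearly to $\mathbf{C}^n$.

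\begin{lemma}\label{algebra}
Let $n\geq4$, and let $h$ be a homogeneous harmonic polynomial of degree $l\leq3$ with values in the algebraic Weyl tensors. If $\zeta\wedge h(\zeta)=0$ for every null vector $\zeta\in\mathbf{C}^n$, then $h=0$.
\end{lemma}

\begin{proof}
Contracting the hypothesis gives $h(\zeta)(\zeta,\cdot,\cdot,\cdot)=0$ for null $\zeta$. Fix a null $\zeta\neq0$ and a null $\zeta^*$ with $\la\zeta,\zeta^*\ra=1$, and let $E=\{\zeta,\zeta^*\}^\perp$. By the hypothesis, $h(\zeta)$ is determined by the trace-free symmetric form
\begin{equation*}
q(\eta,\eta')=h(\zeta)(\zeta^*,\eta,\zeta^*,\eta'),\qquad \eta,\eta'\in E.
\end{equation*}
Let $\eta\in E$ be null and non-zero. Choose $\eta^*\in E$ with $\la\eta,\eta^*\ra=1$, and put $e=\zeta^*+\eta^*$. The vector $\zeta'=\alpha\zeta+\beta\eta$ is null for all $\alpha,\beta$. The polynomial $f(\alpha,\beta)=h(\zeta')(e,\eta,e,\eta)$ is homogeneous of degree $l$, and $f(1,0)=q(\eta,\eta)$.

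Since $h(\zeta')$ annihilates $\zeta'$,
\begin{equation*}
\beta^2f=\alpha^2\,h(\zeta')(e,\zeta,e,\zeta).
\end{equation*}
Evaluating $\zeta'\wedge h(\zeta')=0$ on $(\zeta^*,e,\eta)$, in each pair of arguments, gives
\begin{equation*}
\alpha^2f=(\alpha+\beta)^2\,h(\zeta')(\zeta^*,\eta,\zeta^*,\eta).
\end{equation*}
So $f$ is divisible by $\alpha^2(\alpha+\beta)^2$, and $f=0$ because $l\leq3$.

Thus $q$ vanishes on the null cone of $E$. As $\dim E\geq2$, it is a multiple of the inner product, and being trace-free it is zero. Hence $h$ vanishes on the null cone and is divisible by $|z|^2$. A harmonic polynomial with this property is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{order}]
Let $\mathcal{C}(X,X')=(\nabla_XA)X'-(\nabla_{X'}A)X$ be the Cotton tensor. We have $W=O(r^m)$ and $\mathcal{C}=O(r^{m-1})$, since for $n\geq4$ the tensor $\mathcal{C}$ is a multiple of $\dv W$. If $m=\infty$, read any finite number for $m$ in the first part of the argument. The curvature of \eqref{tractor} is
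\begin{equation*}
\mathcal{K}(X,X')I=\big(0,\ W(X,X')\xi+s\,\mathcal{C}(X,X'),\ \la\mathcal{C}(X,X'),\xi\ra\big).
\end{equation*}
Let $\partial_j$ be a normal coordinate field, and put $J=(J^0,J^1,J^2)=rD_{\partial_j}I$. Since $D_{\dr}I=0$ and $[r\dr,\partial_j]=-\partial_j$,
\begin{equation*}
D_{\dr}J=\mathcal{K}(r\dr,\partial_j)I=\big(0,O(r^{m+2}),O(r^{m+1})\big).
\end{equation*}
Integration gives $J=O(r^{m+2})$. The middle equation then gives $J^1=O(r^{m+3})$, and the first gives $J^0=O(r^{m+4})$. In other words,
\begin{equation*}
\omega s=\nabla s-\xi=O(r^{m+3}),\qquad \nabla\xi+sA-\kappa g=O(r^{m+2}).
\end{equation*}
Both tensors are smooth, so the first estimate may be differentiated. Hence
\begin{equation*}
Q=\nabla^2s+sA-\kappa g-\la Y,\omega s\ra g=O(r^{m+2}),
\end{equation*}
and $N\geq m+2$.

Now suppose that $m<\infty$ and $N\geq m+3$. We must show that $n$ is even and $m\geq n-2$. Let $\hat g=s^{-2}g$. Its Schouten tensor $\hat A$ is $O(r^{m+1})$. This bound may be differentiated, because $s^2\hat A$ is smooth. If $n=3$, the conformal invariance of $\mathcal{C}$ gives $\mathcal{C}=O(r^m)$, contrary to the definition of $m$. So $n\geq4$.

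In the coordinates $z=x/|x|^2$ we have $\hat g_{ij}=\delta_{ij}+O(|z|^{-2})$ and $\hat A_{ij}=O(|z|^{-m-5})$, and each derivative gains a factor $|z|^{-1}$. By the conformal invariance of $W$, the curvature tensor of $\hat g$ is $Z+O(|z|^{-m-5})$, where
\begin{equation*}
Z(z)=|z|^{-4-2m}\,W_m(z)(\varrho\,\cdot,\varrho\,\cdot,\varrho\,\cdot,\varrho\,\cdot).
\end{equation*}
Here $W_m\neq0$ is the leading Taylor polynomial of $W$, and $\varrho$ is the reflection in $z^\perp$. Thus $Z$ is homogeneous of degree $-m-4$, and $Z(-z)=(-1)^mZ(z)$.

The second Bianchi identity gives $dZ=0$. Since $Z$ is trace-free, it is also divergence-free, so its components are harmonic. Hence $Z=|z|^{2-n-2l}h(z)$, where $h\neq0$ is a harmonic polynomial of degree $l=m+6-n$. Comparing parities gives $l\equiv m\pmod 2$, so $n$ is even. The equation $dZ=0$ reads
\begin{equation*}
(n-2+2l)\,z\wedge h=|z|^2dh.
\end{equation*}
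By Lemma \ref{algebra}, $l\geq4$. That is, $m\geq n-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
If $O$ carries a pole, then $N\geq a\geq2n-4$ by Section \ref{proofs} and Lemma \ref{cone}. For $n\geq4$ this is at least $n$, so Proposition \ref{order} excludes $m<n-2$. For $n=3$, $W=0$. This proves $(i)$. Part $(iii)$ follows from Theorem \ref{exist} and $N=m+2$.

In $(ii)$, a conformally flat metric clearly admits a pole. Conversely, suppose $u$ has a pole. Then $g_u$ is a constant multiple of $\hat g=s^{-2}g$, which is Ricci-flat near $O$. So $N=\infty$, and $m=\infty$ because $n$ is odd.

Let $\mathcal{Z}$ be the vector of components of the curvature tensor of $\hat g$ in the coordinates $z$. The curvature of a Ricci-flat metric satisfies $\Delta Rm=Rm*Rm$. Hence the scalar Laplacian of $\hat g$ satisfies
\begin{equation*}
|\Delta_{\hat g}\mathcal{Z}|\leq C\big(|z|^{-3}|\partial_z\mathcal{Z}|+|z|^{-4}|\mathcal{Z}|\big).
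\end{equation*}
Put $\mathcal{U}=s^{(2-n)/2}\mathcal{Z}$. By conformal covariance, $L\mathcal{U}=s^{-(n+2)/2}\Delta_{\hat g}\mathcal{Z}$, and therefore
\begin{equation*}
|\Delta\mathcal{U}|\leq C\big(r|\nabla\mathcal{U}|+|\mathcal{U}|\big).
\end{equation*}
Since $m=\infty$, $\mathcal{U}$ extends smoothly to $O$ and vanishes there to infinite order. By Aronszajn's theorem \cite{A}, a vector-valued solution of $|\Delta\mathcal{U}|\leq C(|\nabla\mathcal{U}|+|\mathcal{U}|)$ with a zero of infinite order vanishes identically. So $\hat g$ is flat near $O$. The conformal curvature of $g$ vanishes on a punctured ball, and by continuity also at $O$.
\end{proof}

\section{H\"older extension and the Harnack inequality}

\begin{proof}[Proof of Corollary \ref{conj}]
If $u$ has no $C^\gamma$ extension, then it has a pole and (B) holds. By Lemma \ref{cone} and homogeneity, $F\leq C\sigma_1$ on $\Gb$. By \eqref{PA},
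\begin{equation*}
f=v^2F(A_u)\leq Cv\,\tr Pv\leq Cr^2\tr Pv.
\end{equation*}
The conclusion follows from (B).
\end{proof}

\begin{proof}[Proof of Corollary \ref{harnack}]
We may enlarge $K$ so that it contains a ball. By Proposition \ref{dich}, admissible functions on $U$ are finite and continuous. Let $u_j$ be admissible with $\max_Ku_j=0$. The functions $w_j=e^{-(n-2)u_j/2}$ are positive supersolutions of $Lw=0$ with $\min_Kw_j=1$. By the weak Harnack inequality \cite[Theorem 8.18]{GT} and the connectedness of $U$, they are locally bounded in $L^1$ and locally bounded away from zero.

So the functions $V_j=e^{\gamma u_j/2}$ are locally bounded. By \eqref{power} and Lemma \ref{holder}, they are locally bounded in $C^\gamma$. A subsequence converges locally uniformly to some $V\in C^\gamma_{loc}$. The function $u=\frac2\gamma\log V$ is finite almost everywhere by Fatou's lemma, and it is admissible by the stability of viscosity inequalities. A zero of $V$ would be a pole of $u$, so $V>0$.

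It follows that $e^{\gamma u/2}$ is bounded in $C^\gamma(K)$ and bounded away from zero on $K$, uniformly over admissible $u$ with $\max_Ku=0$. This is the estimate. The two sufficient conditions come from Theorem \ref{weyl}.
\end{proof}

\section{The cones with $\gamma\leq0$}

By \eqref{radial}, a radial function $\varphi$ satisfies $A_\varphi\in\Gamma$ wherever $b\geq K$ and $y'/r-\gamma b\geq K$, for a large constant $K$. Indeed, after subtracting $Kg/n$, the main term in \eqref{radial} is a non-negative combination of $(\gamma-1)dr^2+g_T$ and $dr^2$. We use two families.

If $\gamma=0$, let
\begin{equation*}
\varphi_\vartheta=\vartheta\log r+r,\qquad 0\leq\vartheta\leq\vartheta_1<2.
\end{equation*}
Then $y'/r=1/r$ and $b\geq c/r$ for small $r$, with $c=c(\vartheta_1)>0$.

If $\gamma<0$, let $\alpha=\frac12\min(|\gamma|,1)$ and
\begin{equation*}
\varphi^\epsilon=2\log r-\tfrac2\alpha\log(\epsilon+r^\alpha)+r,\qquad 0<\epsilon\leq1.
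\end{equation*}
Here $y=y_0+r$, where $y_0=2\epsilon/(\epsilon+r^\alpha)$ satisfies $ry_0'=-\frac\alpha2y_0(2-y_0)$. For small $r$ we have $2-y\geq\frac12(2-y_0)\geq\frac12r^\alpha$. Hence $b\geq\frac14r^{\alpha-1}$ and $y'/r-\gamma b\geq1/r$.

In both cases the Schouten tensor lies in $\Gamma$ on a punctured ball $B_\rho\setminus\{O\}$ that does not depend on $\vartheta$ or $\epsilon$.

\begin{proof}[Proof of Theorem \ref{rest}]
The existence statements follow from $\varphi_\vartheta$ and $\varphi^\epsilon$. The statements about poles follow from Proposition \ref{notA} and Section \ref{proofs}. For $\gamma=0$, Lemma \ref{bounds} gives $0\leq\Theta\leq2$. It remains to prove that $u\leq\Theta\log r+C$, which also shows that $\Theta=2$ means a pole. We may assume $\Theta>0$.

The tensor $\frac12|\nabla u|^2g-du\otimes du$ lies in $\Gb$ when $\gamma=0$. So $\nabla^2u+A\in\Gb$ in the viscosity sense. For $0\leq\vartheta<\Theta$ let $\varphi=\vartheta\log r-r$. Then
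\begin{equation*}
(p+\ell)(\nabla^2\varphi+A)=-1/r+O(1)<0
\end{equation*}
on a punctured ball $B_\rho\setminus\{O\}$ independent of $\vartheta$. Also $u-\varphi\to-\infty$ at $O$. By \eqref{pl}, $u-\varphi$ attains its maximum on $\partial B_\rho$. Let $\vartheta\to\Theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bocher}]
The oscillation of $u$ on $\partial B_r$ is bounded. So Lemma \ref{bounds} gives $2\log r-C\leq u\leq C$. If $u$ has a pole, we are done. Suppose it has none.

Let $\gamma=0$. Then $\Theta<2$. Take $\varphi=\varphi_\vartheta$ with $\Theta<\vartheta\leq1+\Theta/2$. If instead $\gamma<0$, take $\varphi=\varphi^\epsilon$. In either case $u-\varphi\to+\infty$ uniformly on some sequence of spheres shrinking to $O$. Since $A_\varphi\in\Gamma$, the function $u-\varphi$ has no interior local minimum. Hence $u\geq\varphi-C$ in $B_\rho\setminus\{O\}$, with $C$ independent of $\vartheta$ and $\epsilon$. Letting $\vartheta\to\Theta$ gives $u\geq\Theta\log r-C$, and letting $\epsilon\to0$ gives $u\geq-C$.
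\end{proof}

\end{document}
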